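\documentclass[11pt]{article}
\usepackage{a4wide,amssymb,amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\be}{\beta}
\newcommand{\pa}{\partial}
\newcommand{\ka}{\kappa}
\newcommand{\si}{\sigma}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\eop}{\hfill$\square$\medskip}

\begin{document}
\title{Singularity Formation from Small and Generic Data\\ in the Burgers--Hilbert Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the equation $u_t+uu_x=Hu$ on the line, where $H$ is the Hilbert transform, in the spaces $L^2\cap C^{1+\delta}$ and $H^{3/2+\delta}$. For every sufficiently small $\delta>0$ we find smooth, compactly supported data of arbitrarily small norm $\ep$ which blow up before time $C\ep^{-2}$. This time scale is optimal. We deduce that the initial data which blow up form an open and dense set.
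\end{abstract}

\section{Introduction.}

We consider the Burgers--Hilbert equation on the real line,
\begin{equation}\label{BH}
u_t+uu_x=Hu,\qquad u(x,0)=u_0(x),
\end{equation}
where
$$Hf(x)=\frac1\pi P.V.\int_\R\frac{f(y)}{x-y}\,dy.$$
For $0<\delta<1$ we set $E_\delta=L^2(\R)\cap C^{1+\delta}(\R)$, and we write $T(u_0)\in(0,\infty]$ for the lifespan of the solution in this space.

The equation goes back to Marsden and Weinstein \cite{MW} and to Biello and Hunter \cite{BH}, as a model for waves on a vorticity discontinuity. Castro, C\'ordoba and Gancedo \cite{CCG} proved that $T(u_0)<\infty$ if at some point
$$Hu_0(\be_0)>0\qquad\mbox{and}\qquad u_0(\be_0)^3\ge32\pi\|u_0\|_{L^2}^2.$$
Shock formation was later established by Saut and Wang \cite{SW} and by Yang \cite{Y}. See \cite{OP,BNR} for wider classes of perturbed Burgers equations. None of these blow up results for (\ref{BH}) reaches a neighborhood of the zero solution.

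Small solutions behave differently, because the linear flow has period $2\pi$ and alternates compression with expansion. Hunter and Ifrim \cite{HI}, and Hunter, Ifrim, Tataru and Wong \cite{HITW}, showed that data of size $\ep$ in $H^2$ live for a time $c\ep^{-2}$. The computations in \cite{BH,DCG} point to a singularity on this time scale. To our knowledge, blow up from arbitrarily small data had not been proved in any of the spaces $E_\delta$ or $H^k$, $k>3/2$.

Our main result is that there is $\delta_0>0$ with the following property. If $0<\delta\le\delta_0$ and $\mathcal X$ is $E_\delta$ or $H^{3/2+\delta}$, then for all small $\ep$
\begin{equation}\label{main}
c\,\ep^{-2}\le\inf\{T(u_0):\|u_0\|_{\mathcal X}\le\ep\}\le C\ep^{-2},
\end{equation}
and \emph{the set $\{u_0:T(u_0)<\infty\}$ is open and dense in $\mathcal X$}. The number $\delta_0$ is small. Whether the same holds in $H^2$, or in $E_\delta$ for all $\delta<1$, is not settled here.

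In section \ref{smod} we show that every classical solution satisfies a universal log-Lipschitz estimate away from the ends of its interval of existence. In section \ref{ssmall} we prove the upper bound in (\ref{main}). One ingredient is that $F=u+iHu$ satisfies
\begin{equation}\label{key}
(\pa_t+u\pa_x+i+3u_x)F_{xx}=\frac{3i}\pi\int_\R\frac{\big(u(y)-u(x)-u_x(x)(y-x)\big)^2}{(y-x)^4}\,dy,
\end{equation}
a second order analogue of the identity on which \cite{CCG} is based. The right hand side is negligible when $F_x$ varies slowly with $\log|x|$. We let $F_x$ run along a logarithmic spiral. The mean rate of compression at a given scale is then proportional to the area swept out by the larger scales, and this drives a cascade. The use of a small H\"older exponent to reach a leading order model is due to Elgindi and Jeong \cite{EJ} and Elgindi \cite{E}; see also \cite{ES}. A cascade in which each scale amplifies the smaller ones was used for the Euler equations in \cite{CMZ}. In section \ref{sgen} we prove that blow up is generic. The appendix contains the lower bound in (\ref{main}), for all $0<\delta<1$.

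We close with some standard facts. By a solution we mean $u\in L^\infty_tE_\delta\cap C_tL^2$. Solutions are unique, conserve the $L^2$ norm, and exist at least for a time $c/(1+\|u_0\|_{E_\delta})$. The usual transport estimates \cite[Chapter 3]{BCD} give
\begin{equation}\label{transport}
\|u(t)\|_{\mathcal X}\le C\|u_0\|_{\mathcal X}\exp\Big(C\int_0^t(1+\|u_x\|_{L^\infty})\,dt'\Big)
\end{equation}
for $\mathcal X=E_\delta$ and for $\mathcal X=H^k$, $k>3/2$. So the lifespan does not depend on the space. If it is finite, then $u_x$ is unbounded and $\|u(t)\|_{C^{1+\delta}}\to\infty$ as $t\to T(u_0)$. The equation is invariant under translations and under $u\mapsto\lambda^{-1}u(\lambda x,t)$. Since $x\pa_x$ commutes with $H$, the property $(x\pa_x)^ju\in H^\infty$, $j=0,1,2$, is propagated, with bounds that are locally uniform in time.

\section{A modulus of continuity for classical solutions.}\label{smod}

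The following estimate will let us detect a singularity without following the solution all the way to it.

\begin{thm}\label{modulus}
There is an absolute constant $C$ such that every solution of (\ref{BH}) on a time interval $[t^*-\rho,t^*+\rho]$ satisfies
$$|u(x,t^*)-u(y,t^*)|\le C\Big(1+\frac1\rho\Big)|x-y|\log\Big(e^2+\frac{\|u\|_{L^2}^{2/3}}{|x-y|}\Big).$$
\end{thm}

Proof: By scaling we may assume $\|u\|_{L^2}=1$. Put $h=|x-y|$, $N(h)=\log(e^2+1/h)\ge2$ and
$$\mu(t)=\sup_{x\ne y}\frac{|u(x,t)-u(y,t)|}{hN(h)}.$$
Split the kernel of $H$ smoothly at distance one. The far part of $Hu$ is bounded and Lipschitz, by the $L^2$ bound. The near part is bounded by $C\mu$, and for $h\le1$ its increments are at most $C\mu\big(\int_0^hN(r)\,dr+h\int_h^3N(r)\,dr/r\big)$. Hence, for all $h$,
$$|Hu(x)-Hu(y)|\le C(1+\mu)hN(h)^2.$$

Now let $x<y$ move with the velocity $u$, and set $g=\dot h/h$ and $p=g/N(h)$. Then $\dot g=-g^2+(Hu(y)-Hu(x))/h$, and $\frac d{dt}N(h)=-\vartheta g$ with $0\le\vartheta\le1$. It follows that
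$$\dot p\le-N\big(\tfrac12p^2-C(1+\mu)\big).$$
Thus there is an absolute $C_0$ such that $\dot p\le-p^2/2$ whenever $|p|\ge\max(C_0,\mu/4)$.

Let $d(t)=\rho-|t-t^*|$ and $\Gamma=\sup_td(t)\mu(t)<\infty$. Choose a time $t'$ and a pair of trajectories such that $Q=|p(t')|$ satisfies $d(t')Q\ge\Gamma/2$. Then $\mu\le4Q$ for $|t-t'|\le d(t')/2$. Suppose that $Q\ge C_0$ and $d(t')/2\ge2/Q$. Then $|p|$ becomes infinite within time $2/Q$, forward in time if $p(t')<0$ and backward if $p(t')>0$. This is impossible. Therefore $\rho\mu(t^*)\le\Gamma\le\max(8,2C_0\rho)$. \eop

\begin{rem}
The same modulus $|x|\log(1/|x|)$ occurs at the crest of the highest periodic traveling wave \cite{DG}. For two-point arguments of this kind in dissipative equations, see \cite{KNS}.
\end{rem}

\section{Blow up for small initial data.}\label{ssmall}

This section is devoted to the upper bound in (\ref{main}).

\begin{thm}\label{small}
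There are $\delta_0\in(0,1/2)$ and $C$ such that, for every sufficiently small $\ep>0$, there exists $w\in H^\infty(\R)$ with
$$\|w\|_{H^{3/2+\delta_0}}\le\ep\qquad\mbox{and}\qquad T(w)\le C\ep^{-2}.$$
\end{thm}

Proof: We prescribe a solution explicitly at $t=0$. We show that it becomes small when solved backward for a long time, and that it breaks down when solved forward. Throughout, $(x\pa_x)^ju\in H^\infty$ for $j=0,1,2$.

Write $v=Hu$ and $F=u+iv$, which extends holomorphically to the upper half plane. Primes denote $x$-derivatives and dots denote derivatives along trajectories. With $h=y-x$, set
$$q=\frac{u(y)-u(x)}h,\qquad r_f=f(y)-f(x)-f'(x)h,$$
$$D(x)=\frac1{2\pi}\int_\R q^2\,dy,\qquad R(x)=\frac3\pi\int_\R\frac{r_u^2}{h^4}\,dy.$$
Integrals that converge only conditionally at infinity are principal values. We begin with two lemmas on these quantities.

\begin{lemma}\label{ident}
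We have $D''=u''v'-u'v''+R$ and
$$(F')^{\displaystyle\cdot}=-iF'+iD'-u'F',\qquad(F'')^{\displaystyle\cdot}=-(i+3u')F''+iR.$$
If both $x$ and $y$ move with the flow, then $\dot r_F=-ir_F+ir_D-F'(x)r_u$.
\end{lemma}

Proof: As in \cite{CCG}, $\dot u=v$ and $\dot v=-u+uv'-H(uu')=-u+D$. That is, $\dot F=-iF+iD$. Differentiating once gives the equation for $F'$. Together with $\dot h=u'(x)h+r_u$, it gives the equation for $r_F$. Next,
$$q=u'(x)+\frac{r_u}h,\qquad\pa_xq=\frac{r_u}{h^2},\qquad\pa_x^2q=-\frac{u''(x)}h+\frac{2r_u}{h^3},\qquad\int q\,dy=-\pi v(x).$$
Therefore
$$\pi D''=\int\big((\pa_xq)^2+q\,\pa_x^2q\big)\,dy=3\int\frac{r_u^2}{h^4}\,dy-\pi u'v''+\pi u''v'.$$
Inserting this in $(F'')^{\displaystyle\cdot}=-iF''+iD''-2u'F''-u''F'$ gives the equation for $F''$, which is (\ref{key}). \eop

\begin{lemma}\label{local}
Let $\Theta=\max(|x/y|,|y/x|)^{1/10}$. At a fixed time, let $\varrho$ and $\Sigma$ be positive functions on $\R\setminus\{0\}$ such that
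$$\varrho(y)\le K_1\Theta\varrho(x),\qquad\Sigma(y)\le K_1\Theta\Sigma(x),\qquad|xF''(x)|\le\varrho(x),\qquad|F'|+\varrho\le K_1\Sigma.$$
Then, with $\varrho,\Sigma$ evaluated at $x$ and $C=C(K_1)$,
\begin{align}
|F'(y)-F'(x)|&\le C\varrho\,\Theta\min(1,|h/x|),\label{dF}\\
|D'(y)-D'(x)|&\le C\varrho\Sigma\,\Theta^2\min(1,|h/x|),\label{dD}\\
|r_F|+\Sigma^{-1}|r_D|&\le C\varrho\,|x|\min(|h/x|^2,|h/x|^{6/5}).\label{rem}
\end{align}
\end{lemma}

Proof: If $x$ and $y$ have the same sign, (\ref{dF}) follows by integrating $F''$. The function $zF''(z)$ is the Poisson integral of its boundary values, so $|zF''(z)|\le C\varrho(x)$ on the half circle $|z|=|x|$. Integrating along it gives $|F'(x)-F'(-x)|\le C\varrho$, and (\ref{dF}) follows in general.

Integrating (\ref{dF}) gives the bound for $r_F$. Hence $R\le C\varrho^2/|x|$, and $|xD''|\le C\varrho\Sigma$ by lemma \ref{ident}. To prove (\ref{dD}) it remains to compare $D'(x)$ with $D'(-x)$. We have
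$$-\pi v'(x)=\int\frac{r_u}{h^2}\,dy,\qquad\pi D'(x)=-\pi u'(x)v'(x)+\int\frac{r_u^2}{h^3}\,dy.$$
For $k=1,2$, the region $|y|\le2|x|$ contributes $O(\varrho^k)$ to $\int r_u^kh^{-k-1}dy$. Let $q_0(y)=(u(y)-u(0))/y$. By (\ref{dF}), $|q_0(y)-u'(x)|\le C\varrho\Theta$. Also $q-q_0(y)=x(q_0(y)-q_0(x))/h$. So for $|y|>2|x|$,
$$\frac{r_u^k}{h^{k+1}}=\frac{(q_0(y)-u'(x))^k}y+O\Big(\frac{\varrho^k\Theta^k|x|}{y^2}\Big).$$
With $I_k=\int_{|y|>2|x|}q_0(y)^k\,dy/y$ we obtain
$$-\pi v'(x)=I_1+O(\varrho),\qquad\pi D'(x)=I_2-u'(x)I_1+O(\varrho\Sigma).$$
The $I_k$ are even in $x$, and $|I_1|\le C\Sigma$ by the first relation. Thus $|D'(x)-D'(-x)|\le C\varrho\Sigma$. This proves (\ref{dD}), and one more integration gives the bound for $r_D$. \eop

We now define the solution. It depends on small parameters $a,\ka,\nu$ and a large parameter $L$, which will be fixed in this order. Let
$$m(s)=e^{(1+i)s}\quad(s\le0),\qquad m(s)=e^{-\ka s}\quad(s\ge0),$$
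where $0<\ka<1/2$, and put
$$F_0(z)=-\frac{a\nu}2\int_{|\nu\log y|\le L+1}\frac{y\,m(-\nu\log y)}{z+iy}\,dy.$$
Here $y>0$, so $F_0$ is holomorphic in the upper half plane and $\im F_0=H\re F_0$. Let $u$ be the solution with $u(\cdot,0)=\re F_0$. Since $|m(-\nu\log y)|\le y^{-\nu}$, Minkowski's inequality gives
\begin{equation}\label{L2}
\|u\|_{L^2}\le C_\nu\,e^{-L}e^{3L/(2\nu)}.
\end{equation}

Let $X(\be,t)$ be the flow of $u$, with $X(\be,0)=\be$, and let $J=X_\be$. For $\be=\pm e^{-s/\nu}$ define
$$\phi(s,t)=-2\log J,\qquad M(s,t)=\frac{2\be}\nu e^{it}J^3F''(X,t),\qquad B(s,t)=-2e^{it}F'(X,t).$$
There is one set of these functions for each sign of $\be$. We write $\phi^\pm$, $B^\pm$ when the sign matters; otherwise statements refer to both signs. By the definitions,
\begin{equation}\label{sys}
\phi_t=\re(e^{-it}B),\qquad B=\int_{-\infty}^sMe^\phi\,ds',\qquad\phi(s,0)=\phi(-\infty,t)=0.
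\end{equation}

The function $M(s,0)$ is the integral of $a\,m(-\nu\log y)$, over the range of $y$ above, against $-2\be y(\be+iy)^{-3}dy$. This kernel has integral one on $(0,\infty)$ and modulus at most $2\min(y^2/\be^2,|\be|/y)\,dy/y$. Since $|m'|\le\sqrt2|m|$ and $|m(s')|\le e^{|s-s'|}|m(s)|$, we get for small $\nu$
\begin{equation}\label{M0}
|M(s,0)|\le5a|m|,\qquad|M(s,0)-am|\le Ca|m|\big(\nu+\mathbf 1_{|s|>L}\big).
\end{equation}
We shall see that $M$ stays close to $am$. Averaging (\ref{sys}) in $t$ then leads to the following problem in the slow time $\tau=a^2t$.

\begin{lemma}\label{averaged}
There are absolute constants $\tau_0\in(0,1]$, $K_0$, $C$, and a function $\Phi(s,\tau)$ on $\{\tau\le0\}\cup\{s\le0,\ \tau\le\tau_0\}$, such that
\begin{equation}\label{av}
\Phi_{s\tau}=\tfrac12\im(\bar bb_s),\qquad b=\int_{-\infty}^sme^\Phi\,ds',\qquad\Phi(s,0)=\Phi(-\infty,\tau)=0.
\end{equation}
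It satisfies $|\Phi_s|\le K_0-1$ and $e^\Phi\le C(1+|\tau|e^{2\min(s,0)})^{-4/5}$. Moreover $\Phi_s(0,\tau)\ge\tau/5$ for $0\le\tau\le\tau_0$.
\end{lemma}

Proof: For fixed $\tau$ consider the system
$$\Phi_s=\tau A,\qquad A_s=\im(\bar bb_s),\qquad b_s=e^{(1+i)s+\Phi},$$
with $\Phi,A,b$ vanishing at $s=-\infty$. If $|\tau|e^{2s_0}$ is small, the contraction principle in $L^\infty(-\infty,s_0]$ gives a unique solution $\Phi$, and $A=\frac14e^{2s}(1+O(\tau e^{2s}))$. This determines $\tau_0$. By uniqueness and translation in $s$, $\Phi$ is a function of $\tau e^{2s}$ alone. Hence $\Phi_\tau=\Phi_s/(2\tau)=A/2$, which gives (\ref{av}) for $s\le0$.

For negative $\tau$ it is enough to study $\tau=-1$ and all $s\in\R$. From $b_{ss}=(1+i-A)b_s$ we get $A_{ss}=(1-A)A_s+\re(\bar bb_s)$. Integrating,
$$A_s=A-\tfrac12A^2+\tfrac12|b|^2.$$
Thus $A>0$ and $|b_s|\le e^s$, so the solution is global in $s$. The equation also gives $\liminf_{s\to\infty}A\ge2$. Then $b_s$ decays exponentially, $b$ and $A$ are bounded, and $e^\Phi\le C(1+e^{2s})^{-4/5}$. This proves the bounds for $s\le0$.

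For $s\ge0$ and $\tau\le0$, put $P=\Phi_s(0,\tau)\le0$ and define
$$\Phi(s,\tau)=\Phi(0,\tau)-2\log\Big(1-P\,\frac{1-e^{-\ka s}}{2\ka}\Big).$$
Then $\Phi_{s\tau}=P_\tau\,e^{-\ka s+\Phi-\Phi(0,\tau)}$. Since $b_s$ is real for $s\ge0$, the imaginary part of $b$ does not depend on $s$ there, and (\ref{av}) follows from its validity at $s=0$. Finally $\Phi\le\Phi(0,\tau)$ and $|\Phi_s|\le|P|$. \eop

Set $\ka_0=\tau_0/40$. From now on $\ka\in[\ka_0,2\ka_0]$ and $e^{-\ka L/2}\le\nu$. In the next two lemmas all constants are absolute. Define
$$\si=a|m|e^\phi,\qquad\Sigma=\int_{-\infty}^s\si\,ds'.$$
We call the solution \emph{admissible} at time $t$ if, for all $s$,
$$|M|\le6a|m|,\qquad|\phi_s|\le K_0,\qquad|\phi^+-\phi^-|\le1.$$
These conditions can be used in continuity arguments. Indeed, for a smooth solution $\phi_t$ and $\phi_{st}$ are bounded, and $M/m\to0$ as $|s|\to\infty$, locally uniformly in $t$, because $(1+x^2)F''$ is bounded.

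\begin{lemma}\label{reduced}
Let $\nu$ be small, and let the solution be admissible between the times $0$ and $t$. Then
\begin{equation}\label{err}
\frac{|M(s,t)-M(s,0)|}{a|m|}+|\phi^+-\phi^-|\le C\nu\min\Big\{\Big|\int_0^t\si\,dt'\Big|,\ \si(s,0)+\si(s,t)+\Big|\int_0^t\si\Sigma\,dt'\Big|\Big\}.
\end{equation}
If in addition $\Sigma\le1$ between these times, then
\begin{equation}\label{mean}
\Big|\phi_s-\frac12\int_0^t\im(\bar BB_s)\,dt'\Big|\le C\Big(\si(s,0)+\si(s,t)+\Big|\int_0^t\si\Sigma(\nu+\Sigma)\,dt'\Big|\Big).
\end{equation}
\end{lemma}

Proof: At each time we place the origin at $X(0,t)$, so that the label $\be$ corresponds to $x=\int_0^\be J$. Since $|\be\pa_\be\log J|\le\nu K_0/2$, we have $1/2\le x/(\be J)\le2$. Therefore
$$|xF''|\le6\nu\si,\qquad|F'|\le3\Sigma.$$
From $|\pa_s\log\si|\le K_0+1$ we get $\si\le(K_0+1)\Sigma$, and so $|\pa_s\log\Sigma|\le K_0+1$. Let $x,y$ have labels $\be,\be'$, of any signs. Admissibility gives $|\log|\be/\be'||\le2|\log|x/y||+C$. It also shows that $\log\si$ and $\log\Sigma$ differ at these two points by at most $1+\nu(K_0+1)|\log|\be/\be'||$. So lemma \ref{local} applies with $\varrho=6\nu\si$ and an absolute $K_1$.

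By lemma \ref{ident}, $M_t=(2i\be/\nu)e^{it}J^3R$. Put $\tilde r=e^{it}r_F$ and expand $r_u^2=(\re(e^{-it}\tilde r))^2$. This gives
$$M_t=\sum_{k\in\{-1,1,3\}}e^{ikt}Q_k,\qquad Q_k=c_k\frac\be\nu J^3\int\frac{Z_k}{h^4}\,dy,$$
where the $c_k$ are numerical constants and $Z_k$ is $\tilde r^2$, $|\tilde r|^2$ or $\bar{\tilde r}^2$. To differentiate $Q_k$ in time we write $dy=J(\be')\,d\be'$. The logarithmic derivative of $J(\be)^3J(\be')h^{-4}$ is $3u'(x)+u'(y)-4q=O(\varrho\Theta)$, while $|\dot{\tilde r}|\le|r_D|+|F'(x)||r_F|$. By (\ref{rem}), the integrals converge and
$$|Q_k|\le C\frac{|\be|J^3\varrho^2}{\nu|x|}\le C\nu a|m|\si,\qquad|\pa_tQ_k|\le C\nu a|m|\si\Sigma.$$
Similarly, $(\phi^+-\phi^-)_t=\re(e^{-it}(B^+-B^-))$ and $B_t=-2e^{it}(iD'-u'F')$. So (\ref{dF}) and (\ref{dD}) give
$$|B^+-B^-|\le C\nu\si,\qquad|\pa_t(B^+-B^-)|\le C\nu\si\Sigma.$$
We obtain (\ref{err}) by integrating in time, either directly or by parts.

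Next, $B_{st}=B_s\re(e^{-it}B)+O(\nu\si^2)$. In particular $|B_{st}|\le C\si\Sigma$ and $|B_t|\le C\Sigma^2$. By (\ref{sys}),
\begin{align*}
\phi_{st}&=\pa_t\re(ie^{-it}B_s)+\im(e^{-it}B_{st})\\
&=\pa_t\re(ie^{-it}B_s)+\tfrac12\im(\bar BB_s)+\tfrac12\im(e^{-2it}BB_s)+O(\nu\si^2).
\end{align*}
Since $|BB_s|\le C\si\Sigma$ and $|\pa_t(BB_s)|\le C\si\Sigma^2$, integrating the third term by parts proves (\ref{mean}). \eop

We can now solve backward in time. Let
$$\zeta(s,t)=a^2|t|e^{2\min(s,0)},\qquad T_L=(\nu e^L/a)^2,\qquad t_0=\tau_0/a^2.$$
Below, $\Phi$ and $b$ are evaluated at $(s,a^2t)$.

\begin{lemma}\label{backward}
If $a$ and $\nu$ are smaller than an absolute constant, the following hold.

(a) The solution exists and is admissible on $[-T_L,0]$, and there $e^\phi\le C(1+\zeta)^{-3/4}$.

(b) The ordinary differential equation in $L^\infty(-\infty,0]$
\begin{equation}\label{model}
\phi^0_t=\re\Big(e^{-it}\int_{-\infty}^sam\,e^{\phi^0}ds'\Big),\qquad\phi^0(s,0)=0,
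\end{equation}
has a solution on $[0,t_0]$, and $|\phi^0_s-\Phi_s|\le Ca$.
\end{lemma}

Proof: For (a), consider an interval $[t_*,0]\subset[-T_L,0]$ on which the solution is admissible and
\begin{equation}\label{boot}
|\phi-\Phi|\le\tfrac1{20}\log(e+\zeta).
\end{equation}
We shall improve all these bounds. By lemma \ref{averaged}, $e^\phi+e^\Phi\le C(1+\zeta)^{-3/4}$. Put
$$\si_1=a|m|(1+\zeta)^{-3/4},\qquad\Sigma_1=ae^{\min(s,0)}(1+\zeta)^{-1/2},\qquad s_+=\max(s,0).$$
Then $\si\le C\si_1$ and $\int_{-\infty}^s\si_1\le C\Sigma_1\le Ca$. For fixed $s$,
\begin{equation}\label{measure}
\si_1\Sigma_1\,d|t|=e^{-\ka s_+}(1+\zeta)^{-5/4}\,d\zeta.
\end{equation}
Thus (\ref{err}) and (\ref{M0}) give
$$|\phi^+-\phi^-|\le C\nu,\qquad|M|\le(5+C\nu)a|m|,\qquad|M-am|\le Ca|m|(\nu+\mathbf 1_{|s|>L}).$$

We estimate the effect of the two cutoffs. Since $|t|\le T_L$, we have $e^{-L}\le\nu\zeta^{-1/2}e^{\min(s,0)}$. Together with $e^{-\ka L/2}\le\nu$ this yields
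$$\mathbf 1_{|s|>L}\le\nu\big(\zeta^{-1/2}+e^{\ka s_+/2}\big),\qquad\int_{-\infty}^s\si_1\mathbf 1_{|s'|>L}\,ds'\le C\nu(1+\zeta^{-1/2})\Sigma_1.$$
Let $\Psi(z)$ be the supremum of $|\phi-\Phi|$ over the points of $\R\times[t_*,0]$ at which $\zeta\le z$. As $\zeta$ is nondecreasing in $s$, comparing $B_s$ with $ab_s$ and $B$ with $ab$ gives
$$|\bar BB_s-a^2\bar bb_s|\le C\si_1\Sigma_1e^{\ka s_+/2}\big(\nu+\nu\zeta^{-1/2}+\Psi(\zeta)\big).$$
Subtract the time integral of (\ref{av}) from (\ref{mean}) and use (\ref{measure}). We find
\begin{equation}\label{ps}
|\phi_s-\Phi_s|\le Ca|m|+Ce^{-\ka s_+/2}\int_0^\zeta G(z)\,dz,\qquad G(z)=\frac{(a+\nu)(1+z^{-1/2})+\Psi(z)}{(1+z)^{5/4}}.
\end{equation}
Now integrate in $s$. For $s<0$ we have $ds=d\zeta/(2\zeta)$, and for $s>0$ the variable $\zeta$ is constant. Therefore
$$\Psi(\zeta)\le Ca+C\int_0^\zeta\Big(1+\log\frac\zeta z\Big)G(z)\,dz\le Ca+C\log(e+\zeta)\int_0^\zeta(1+|\log z|)G(z)\,dz.$$
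Gronwall's inequality for $\Psi(\zeta)/\log(e+\zeta)$ gives $\Psi(\zeta)\le C(a+\nu)\log(e+\zeta)$. Then (\ref{ps}) gives $|\phi_s-\Phi_s|\le C(a+\nu)$. So (\ref{boot}) and admissibility hold with room to spare. Since also $|u_x|\le3\Sigma\le Ca$, the solution continues to $t=-T_L$.

For (b), observe that (\ref{model}) is (\ref{sys}) with $M\equiv am$. The derivation of (\ref{mean}) applies to it with $\nu=0$ as long as $|\phi^0_s|\le K_0$. The argument just given then applies on $(-\infty,0]\times[0,t_0]$, with $\nu=0$ and without cutoffs. It keeps $\phi^0$ bounded and gives the stated estimate. \eop

Fix $a$ so small that lemma \ref{backward} holds and the bound $Ca$ in (b) is at most $\ka_0/2$. We turn to positive times.

\begin{lemma}\label{forward}
There is $\ka\in[\ka_0,2\ka_0]$ such that, if $\nu$ is small enough and $L\ge L_0(\nu)$, the solution does not exist on all of $[0,t_0+1]$.
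\end{lemma}

Proof: The function
$$S^0(t)=\phi_s^0(0,t)=a\int_0^te^{\phi^0(0,t')}\cos t'\,dt'$$
does not depend on $\ka$, $\nu$ or $L$. By lemmas \ref{averaged} and \ref{backward}(b), $S^0\ge-\ka_0/2$ and $S^0(t_0)>4\ka_0$. It has finitely many critical values on $[0,t_0]$, and we choose $\ka$ so that $2\ka$ is not one of them. Considering the first time at which $S^0=2\ka$, we find $0<t_1<t_2<t_0$ and $\eta>0$ with
\begin{equation}\label{cross}
S^0\le2\ka-2\eta\ \mbox{ on }[0,t_1],\qquad\cos t\ge\eta\ \mbox{ on }[t_1,t_2],\qquad S^0(t_2)\ge2\ka+2\eta.
\end{equation}

Suppose that the solution exists on $[0,t_0+1]$, and define
$$S(s,t)=\int_0^t\si\cos t'\,dt',\qquad U(s,t)=\int_0^t\si\,dt'.$$
Consider the largest interval $[0,t_*]\subset[0,t_2]$ on which the solution is admissible and
\begin{equation}\label{boot2}
\sup_sU\le K,\qquad S(L/2,t)\le3\ka/2,
\end{equation}
where $K$ is a large constant. In this proof $c$ and $C$ may depend on $a,\ka,\eta$, but not on $K,\nu,L$. We write $o(1)$ for a quantity that tends to zero as $\nu\to0$ with $K$ fixed, uniformly in $s$, $t$ and $L\ge L_0(\nu)$. By (\ref{err}) and (\ref{M0}),
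$$\phi^+-\phi^-=o(1),\qquad|M|\le(5+o(1))a|m|,\qquad|M-am|\le a|m|\big(o(1)+C\mathbf 1_{|s|>L}\big).$$

First let $s\le0$. Here $\phi$ solves (\ref{model}) with $am$ replaced by $M$, and $\|M-am\|_{L^1(-\infty,0)}=o(1)$. Continuous dependence gives $\phi=\phi^0+o(1)$. Consequently
$$\phi_s=\phi^0_s+o(1),\qquad U\le C,\qquad S(0,t)=S^0(t)+o(1).$$

Next let $0\le s\le L$. Here $m$ is real, so (\ref{sys}) and $U\le K$ give $\phi_s=S+o(1)$. Since $\si_s=(\phi_s-\ka)\si$, we obtain a Riccati equation in the variable $s$:
\begin{equation}\label{ric}
S_s=\int_0^t(\phi_s-\ka)S_t\,dt'=\tfrac12S(S-2\ka)+o(1).
\end{equation}
The equilibrium $0$ attracts and the equilibrium $2\ka$ repels. Using $S(0,t)\ge-\ka$ and $S(L/2,t)\le3\ka/2$, we conclude that
\begin{equation}\label{Sbound}
-\ka\le S\le2\ka+o(1)\ \mbox{ for }0\le s\le L,\qquad S(L,t)=o(1).
\end{equation}
If $t\le t_1$, then $S(0,t)\le2\ka-\eta$. Hence $S\le\ka/4$ for $s_1\le s\le L$, where $s_1$ depends only on $\ka$ and $\eta$. It follows that $\si+U\le Ce^{-\ka s/2}$ for $t\le t_1$. If $t\ge t_1$, then (\ref{cross}) gives
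$$U(s,t)\le U(s,t_1)+\eta^{-1}\big(S(s,t)-S(s,t_1)\big).$$
In both cases $U\le C$ for $0\le s\le L$, and $U(L,t)=o(1)$.

Finally let $s\ge L$. Here $|\phi_s|\le6U$, so $U_s\le3U^2-\ka U$. Thus $U$ and $\phi_s$ remain $o(1)$.

Taking $K$ large and then $\nu$ small, we have improved admissibility and the first bound in (\ref{boot2}). Suppose that $S(L/2,t)=3\ka/2$ at some $t\le t_*$, for one of the two signs. Then $t>t_1$, and (\ref{ric}) forces $S\ge3\ka/2$ for $0\le s\le L/2$. Therefore $\si\ge ce^{\ka s/4}$ in this range. For $L/2-1\le s\le L/2$ and large $L$,
$$-2u_x=\phi_t(s,t)=\phi_t(0,t)+\int_0^s(\cos t+o(1))\,\si\,ds'\ge ce^{\ka L/8}.$$
Since $|\phi_s|\le K_0$, the corresponding particles fill an interval of length at least $e^{-CL/\nu}$. For large $L$ the solution exists on $[t-1,t+1]$, by our assumption and lemma \ref{backward}(a). Theorem \ref{modulus} and (\ref{L2}) then give $e^{\ka L/8}\le CL/\nu$. This is false for $L\ge L_0(\nu)$.

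Hence $t_*=t_2$. But $S(0,t_2)\ge2\ka+\eta$ by (\ref{cross}), which contradicts (\ref{Sbound}). \eop

To finish the proof of theorem \ref{small}, fix $\ka$ and $\nu$ as in lemma \ref{forward}. Constants may now depend on every parameter except $L$. Let $\lambda=e^{L/\nu}$ and
$$w(x)=\lambda^{-1}u\big(X(0,-T_L)+\lambda x,\,-T_L\big).$$
By lemmas \ref{backward} and \ref{forward},
$$T(w)\le T_L+t_0+1\le Ce^{2L}.$$
At $t=-T_L$ we have $\zeta=\nu^2e^{2L+2\min(s,0)}$. Treating separately $s\le-L$, $-L\le s\le0$ and $s\ge0$, lemma \ref{backward}(a) gives
$$\si\le Ce^{-L}\min\big(1,e^{-\ka(s+L)}\big)=Ce^{-L}\min\big(1,|\be/\lambda|^{\ka\nu}\big).$$
It also gives $J\ge c$, so that $|X(\be,-T_L)-X(0,-T_L)|\ge c|\be|$. Recalling (\ref{L2}) and the bound $|xF''|\le6\nu\si$, we obtain
$$\|w\|_{L^2}\le Ce^{-L},\qquad|xw''(x)|\le Ce^{-L}\min(1,|x|^{\ka\nu}).$$
Put $\delta_0=\ka\nu/2$ and $1/p=1-\delta_0$. Then $\|w''\|_{L^p}\le Ce^{-L}$, and the Sobolev inequality yields $\|w\|_{H^{3/2+\delta_0}}\le Ce^{-L}$. It remains to choose $L$ with $Ce^{-L}=\ep$. \eop

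\begin{rem}
Dilating $w$ changes neither its lifespan nor its $\dot H^{3/2}$ norm. So for any $k>3/2$ there are smooth data with $\|w\|_{\dot H^{3/2}}+\|w\|_{\dot H^k}\le\ep$ and $T(w)\le C\ep^{-2}$, with $C$ independent of $k$. The restriction on $\delta_0$ comes from requiring the $L^2$ norm to be small as well. Note also that the shape of $w$ depends on $\ep$.
\end{rem}

\section{Blow up for generic initial data.}\label{sgen}

We now show that a small perturbation makes any solution blow up.

\begin{thm}\label{generic}
Let $0<\delta\le\delta_0$, and let $\mathcal X$ be $E_\delta$ or $H^{3/2+\delta}$. The set of $u_0\in\mathcal X$ with $T(u_0)<\infty$ is open and dense. More precisely, there are $C$ and $\ep_0>0$ such that for every $u_0\in\mathcal X$ and $0<\ep\le\ep_0$ there is $\varphi\in C_c^\infty(\R)$ with
$$\|\varphi\|_{\mathcal X}\le\ep,\qquad T(u_0+\varphi)\le C\ep^{-2}.$$
\end{thm}

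Proof: We need the upper semicontinuity of the lifespan, under a weak notion of convergence.

\begin{lemma}\label{usc}
Let $0<\delta<1$. If $u_0^n$ is bounded in $E_\delta$ and converges pointwise to $u_0$, then
$$\limsup_{n\to\infty}T(u_0^n)\le T(u_0).$$
\end{lemma}

Proof: Suppose that $T(u_0^n)>T+\rho$ along a subsequence, for some $T,\rho>0$. After decreasing $\rho$, the local theory bounds the solutions $u^n$ in $E_\delta$ on $[0,\rho]$. On $[\rho,T]$ we combine theorem \ref{modulus} with
$$|u^n_x(x)|\le h^{-1}|u^n(x+h)-u^n(x)|+h^\delta\|u^n\|_{E_\delta},\qquad h=(e+\|u^n\|_{E_\delta})^{-1/\delta}.$$
This gives $\|u^n_x\|_{L^\infty}\le C\log(e+\|u^n\|_{E_\delta})$, with $C$ independent of $n$. By (\ref{transport}) and Gronwall's inequality, $u^n$ is bounded in $E_\delta$ on $[0,T]$. The equation then bounds $u^n_t$ in $L^2\cap L^\infty$. A subsequence converges locally uniformly, and weakly in $L^2$, to a solution on $[0,T]$ with initial value $u_0$. Hence $T(u_0)\ge T$. \eop

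Since $H^{3/2+\delta}\subset E_\delta$, the lemma shows that $\{T<\infty\}$ is open in $\mathcal X$. It also allows us to replace the function $w$ of theorem \ref{small} by a nearby function in $C_c^\infty$. So there is $\psi\in C_c^\infty$ with $\|\psi\|_{\mathcal X}\le\ep$ and $T(\psi)\le C\ep^{-2}$.

Given $u_0\in\mathcal X$, the functions $u_0(\cdot+n)+\psi$ are bounded in $E_\delta$ and converge pointwise to $\psi$. By the lemma and translation invariance,
$$T\big(u_0+\psi(\cdot-n)\big)\le T(\psi)+1$$
for large $n$. We take $\varphi=\psi(\cdot-n)$. \eop

\begin{rem}
The symmetry $u\mapsto u(-x,-t)$ shows that the data which blow up in both time directions also form an open and dense set. Openness holds in every $E_\delta$, $0<\delta<1$, and every $H^k$, $k>3/2$. In each of these spaces the proof shows that density is equivalent to the existence of arbitrarily small data which blow up. We do not know whether every nonzero solution on the line blows up. On the circle this is false, since there are smooth traveling waves \cite{CCZ}.
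\end{rem}

\section{Appendix}

The lower bound in (\ref{main}) was proved in $H^2$ in \cite{HI,HITW}. Since we need it at lower regularity, we include a proof.

\begin{lemma}
Let $0<\delta<1$. If $\|u_0\|_{E_\delta}\le\ep$ and $\ep$ is small, then $T(u_0)\ge c_\delta\,\ep^{-2}$.
\end{lemma}

Proof: Write $X=\be+\xi$ and $f=u\circ X$. Equation (\ref{BH}) becomes
$$\xi_t=f,\qquad f_t=H_\xi f,\qquad H_\xi f(\be)=\frac1\pi P.V.\int_\R\frac{f(\be')X_\be(\be')}{X(\be)-X(\be')}\,d\be'.$$
The operators $H_\xi$ are uniformly bounded on $E_\delta$ for complex $\xi$ of small norm in $E_\delta$. On $L^2$ this follows from Calder\'on's theorem \cite{Ca}: the kernel $(\xi(\be)-\xi(\be'))^n/(\be-\be')^{n+1}$ defines an operator of norm at most $C^{n+1}\|\xi_\be\|_{L^\infty}^n$. For the derivative we use
$$\pa_\be H_\xi f=\frac{X_\be(\be)}\pi P.V.\int_\R\frac{f_\be(\be')}{X(\be)-X(\be')}\,d\be'.$$
The classical H\"older estimate for the Cauchy integral applies to this expression, after an integration by parts in the region $|\be-\be'|>1$.

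Thus $\xi\mapsto H_\xi$ is analytic near $0$, and the system is an ordinary differential equation in $E_\delta\times E_\delta$. This also proves the local existence statement in the introduction. Write
$$H_\xi=H+\mathcal A[\xi]+O(\|\xi\|_{E_\delta}^2),$$
with $\mathcal A$ linear. For real $\xi$ the operator $H_\xi$ is conjugate to $H$. So $H_\xi^2=-I$, and $\mathcal A[\xi]$ anticommutes with $H$.

For $0\le t\le2\pi$ we have, in $E_\delta$,
$$f=e^{tH}u_0+O(\ep^2),\qquad\xi=\xi_1+O(\ep^2),\qquad\xi_1=Hu_0-He^{tH}u_0,$$
where $e^{tH}=\cos t+H\sin t$. By Duhamel's formula and the anticommutation,
$$f(2\pi)=u_0+\int_0^{2\pi}\mathcal A[\xi_1(t)]\,e^{2tH}u_0\,dt+O(\ep^3).$$
The integral vanishes, because $\xi_1$ contains only the time frequencies $0,\pm1$ and $e^{2tH}$ only $\pm2$. Moreover $\xi(2\pi)=O(\ep^2)$, so composition with $X^{-1}$ increases the norm by a factor at most $1+C\ep^2$. Hence $\|u(2\pi)\|_{E_\delta}\le\ep+C\ep^3$. This step can be repeated $c\ep^{-2}$ times before the norm reaches $2\ep$. \eop

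\end{document}
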